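\documentclass[11pt]{article}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\cM}{\mathcal M}

\title{\textbf{Einstein Metrics on $S^7$, $S^{13}$ and $S^{25}$\\ with Wallach Principal Orbits}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The groups $SU(3)$, $Sp(3)$ and $F_4$ act on $S^7$, $S^{13}$ and $S^{25}$ with the Wallach flag manifolds as principal orbits. Siffert found an infinite sequence of invariant Einstein metrics on $S^7$, all of which descend to $\RP^7$. We show that $S^{13}$ and $S^{25}$ each carry at least two inhomogeneous invariant Einstein metrics, which also descend to projective space. However, the moduli spaces of invariant Einstein metrics on $\RP^{13}$ and $\RP^{25}$ are compact, so her degenerating sequence has no analogue there.

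On $S^7$ we realize every odd nodal number. We also construct a second infinite sequence, whose members have no symmetry exchanging the singular orbits. It forms a single Ricci-flat bubble and converges to an Einstein space with one conical point. No step of the proof is computer-assisted.
\end{abstract}

\section{Introduction}

Cartan's isoparametric foliations with three principal curvatures of multiplicity $d=2,4,8$ give three closely related cohomogeneity-one actions on spheres. The group $G=SU(3),Sp(3),F_4$ acts on the unit sphere $S^{3d+1}$ in the traceless Hermitian $3\times3$ matrices over $\mathbb C,\mathbb H,\mathbb O$. The principal orbit is
\[
G/K=SU(3)/T^2,\qquad Sp(3)/Sp(1)^3,\qquad F_4/\mathrm{Spin}(8),
\]
and both singular orbits are projective planes. Siffert \cite{Sif} proved that for $d=2$ there are infinitely many invariant Einstein metrics. This paper treats all three actions, and shows that her sequence is not the only one on $S^7$.

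An invariant metric is given by three functions $f_1,f_2,f_3$ on the orbit interval. On the sphere, $f_1$ vanishes at one end and $f_2$ at the other. If $f_1$ vanishes at both ends, the manifold is an $S^{d+1}$-bundle $M_d$ over the projective plane. The \emph{nodal number} is the number of principal orbits on which $f_1=f_2$. Let $\cM_d$ be the space of $G$-invariant metrics on $\RP^{3d+1}$ with $\Ric=3d\,g$, up to equivariant diffeomorphism. Their lifts are exactly the reflection-symmetric metrics on the sphere, the class considered in \cite{Sif}.

\begin{theorem}[Main theorem]\label{main}
Normalize Einstein metrics by $\Ric=3d\,g$.
\begin{enumerate}
\item[\rm(A)] Let $k\ge1$ be any integer if $d=2$, let $1\le k\le4$ if $d=4$, and let $1\le k\le3$ if $d=8$. There is an invariant Einstein metric with nodal number $k$ and with $f_3^2>f_1^2+f_2^2$ on all principal orbits. For odd $k$ it lives on $S^{3d+1}$ and descends to $\RP^{3d+1}$. For even $k$ it lives on $M_d$.
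\item[\rm(B)] For $d=4,8$ there is also a non-round element of $\cM_d$ with nodal number $1$. Thus $S^{13}$ has at least two non-isometric inhomogeneous $Sp(3)$-invariant Einstein metrics, and $S^{25}$ has at least two that are $F_4$-invariant.
\item[\rm(C)] The spaces $\cM_4$ and $\cM_8$ are compact. They have finitely many components, and only finitely many volumes occur. The space $\cM_2$ has infinitely many components.
\item[\rm(D)] There is a sequence of pairwise non-isometric $SU(3)$-invariant Einstein metrics on $S^7$, none of which has an isometry exchanging the singular orbits. The size of one singular orbit has a positive limit. The size $b_j$ of the other satisfies
\[
\frac{\sqrt{15}}2\log\frac1{b_j}=j\pi+\theta_*+o(1)
\]
for a constant $\theta_*$. Away from the small orbit, the metrics converge smoothly to an Einstein metric on the one-point compactification of $\Lambda^2_-\mathbb{CP}^2$. Its only singularity is a conical point, with link the K\"ahler--Einstein metric on $SU(3)/T^2$.
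\end{enumerate}
\end{theorem}

For $d=2$ the metrics in (A) can be chosen to obey Siffert's logarithmic law, on $M_2$ as well as on $S^7$; see Proposition~\ref{quant}.

We do not prove uniqueness for a given $k$, or that the bounds $4$ and $3$ in (A) are optimal. We also do not know whether the compactness in (C) holds on $S^{13}$ and $S^{25}$ without the antipodal symmetry.

\subsection{The shooting problem and the mechanism}

Solutions leaving a singular orbit depend on two parameters. When the orbit is small, the relevant solutions are close to the sine cone over a non-normal Einstein metric on $G/K$. There $\zeta=\log(f_2/f_1)$ approximately solves
\[
\ddot\zeta+3d\cot t\,\dot\zeta+\mu\csc^2t\,\zeta=0,\qquad \mu=10,\ \tfrac{88}3,\ \tfrac{460}7\quad(d=2,4,8).
\]
The indicial roots are complex only for $d=2$. In the other two cases the solutions still turn through more than four, respectively three, quarter turns before $t=\pi/2$. We use this finite rotation in a degree argument on one large rectangle of parameters. No matching estimates are needed.

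Compactness for $d=4,8$ comes from an identity that determines which of the two real indicial roots the nonlinear solutions select. Part (D) comes from desingularizing a singular Einstein metric that is not a sine cone.

\paragraph{Earlier work.}
B\"ohm \cite{Bohm} constructed infinite sequences on $S^5,\dots,S^9$, and introduced the method of counting oscillations around a sine cone. Nienhaus and Wink \cite{NW} used a finite rotation around the sine cone to obtain metrics on $S^{10}$; our use of finite rotation follows their idea. Computer-assisted proofs give doubly warped metrics on $S^{11},S^{12},S^{13}$ \cite{BH,Wang}, and three-function metrics on complex projective spaces \cite{CR}. All odd-dimensional spheres of dimension at least five carry infinitely many families of Sasaki--Einstein metrics \cite{BGK,LST}. We know of no earlier inhomogeneous cohomogeneity-one Einstein metric on a sphere of dimension above $13$.

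For Wallach orbits, Chiu \cite{Chiu} gave numerical evidence for compact solutions, and Chi \cite{Chi} constructed complete Ricci-flat metrics for all three values of $d$. The hypersurface $f_3^2=f_1^2+f_2^2$ and the barrier in Lemma~\ref{order} are taken from Chi's paper. He also obtained an Einstein metric on $M_2$ with $f_2\equiv f_3$ \cite{Chi2}; those in (A) do not have this symmetry.

From \cite{Sif} we take the closing conditions at the minimal orbit, the rescaling for large anisotropy, and the Ricci-flat threshold with its analytic sign change. We reprove these in the form needed here. See \cite{Sif2} for related sequences on products of spheres.

\paragraph{Organization of the paper.}
Section~2 sets up the equations. Section~3 describes how solutions can degenerate, and Section~4 studies the linearization on the sine cones. Section~5 constructs the metrics in (A) and (B). Section~6 proves (C), and Section~7 constructs the metrics in (D). Section~8 proves the logarithmic laws and distinguishes the metrics up to isometry.

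\section{The invariant Einstein equations}

\subsection{Metrics and singular data}

Put $n=3d$ and $\kappa=5-4/d\in\{3,4,9/2\}$. We use the following facts from \cite[\S\S1--2]{Chi}. The isotropy representation of $G/K$ is a sum of three inequivalent $d$-dimensional modules $\mathfrak m_i$, permuted by the Weyl group. Each $\mathfrak m_i$ is tangent to a sphere $K_i/K=S^d$. If the normal metric $Q$ gives these spheres curvature one, an invariant metric is
\[
g=dt^2+\sum_i f_i(t)^2Q|_{\mathfrak m_i}.
\]
With $Z_i=f_i/(f_jf_l)$ and $\{i,j,l\}=\{1,2,3\}$, the Ricci eigenvalues of the orbit satisfy
\begin{equation}\label{ricci}
r_i=\frac d8(2\kappa Z_jZ_l+Z_i^2-Z_j^2-Z_l^2),\qquad
r_i-r_j=\frac d4(Z_i-Z_j)(Z_i+Z_j-\kappa Z_l).
\end{equation}
If $f_1$ collapses smoothly at $t=0$, then after scaling
\begin{equation}\label{data}
f_1=0,\quad \dot f_1=1,\quad f_2=f_3=1,\quad \dot f_3=-\dot f_2=c\qquad\text{at }t=0 .
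\end{equation}
For all real $\lambda$ and $c$ there is a smooth metric near the singular orbit with these data and $\Ric=n\lambda g$ \cite{EW}. We call it the \emph{solution $(\lambda,c)$}, and always take $\lambda\ge0$. After rescaling to $\Ric=ng$, its singular orbit has size $b=\sqrt\lambda$. The parameter $\beta$ of \cite{Sif} is $-c$.

\subsection{The equations and the closing conditions}

Set
\[
L_i=\dot f_i/f_i,\quad H=d\sum L_i,\quad |L|^2=d\sum L_i^2,\quad R=d\sum r_i,\quad m=(f_1f_2f_3)^{1/3}.
\]
Write $\Delta u=\ddot u+H\dot u=m^{-n}(m^n\dot u)^{\displaystyle\cdot}$. The Einstein equations are
\begin{equation}\label{ein}
\Delta\log f_i=r_i-n\lambda,\qquad \dot H=-|L|^2-n\lambda,\qquad H^2-|L|^2=R-n(n-1)\lambda .
\end{equation}

We need the dependence on parameters in a slightly extended form. The substitution $t\to\varepsilon t$, $f_1\to\varepsilon f_1$ preserves the form of \eqref{data} and \eqref{ein}. It replaces $Z_1$ by $\varepsilon^2Z_1$ in \eqref{ricci}, and $(\lambda,c)$ by $(\varepsilon^2\lambda,\varepsilon c)$. We call the result the \emph{$\varepsilon$-system}; it makes sense at $\varepsilon=0$.

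Take as unknowns $\log(f_1/t)$, $\log(f_2f_3)$, $t^{-1}\log(f_3/f_2)$ and their images under $t\,d/dt$. The equations become $t\dot X=\Phi(t,X)$, with $\Phi$ analytic. At the initial point $\Phi=0$, and $D_X\Phi$ has eigenvalues
\[
-1,\quad 2-2d,\quad 0,\quad 1-d,\quad 0,\quad -1-d.
\]
None is positive. By the standard theory of such singular equations, the smooth solution is unique and is analytic in $t$ and in all three parameters, including at $\varepsilon=0$.

A solution cannot become singular in finite time while $H>0$. Indeed, $\int|L|^2$ is then bounded, hence so are $\log f_i$, $r_i$ and $L_i$. Let $T\le\infty$ be the first zero of $H$. It is finite if $\lambda>0$. Since $H$ is strictly decreasing, $T$ is continuous wherever it is finite, and it is analytic for $\lambda>0$.

There are two ways to close a solution by reflection at $T$:
\begin{align}
f_1=f_2,\quad L_3=0&\qquad\text{at }T,\label{odd}\\
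L_1=L_2,\quad L_3=0&\qquad\text{at }T.\label{even}
\end{align}
By ODE uniqueness, \eqref{odd} gives $(f_1,f_2,f_3)(2T-t)=(f_2,f_1,f_3)(t)$. This is a smooth metric on the manifold with singular isotropy groups $K_1,K_2$, which is $S^{n+1}$. Likewise \eqref{even} gives $f_i(2T-t)=f_i(t)$, a smooth metric on the double $M_d$.

The antipodal map reverses the orbit interval and exchanges $\mathfrak m_1$ and $\mathfrak m_2$. Hence $\cM_d$ is the real-analytic subset of $\{(\lambda,c):\lambda>0\}$ defined by \eqref{odd}.

Put $w_i=f_i^2/f_3^2=Z_i/Z_3$, $S=w_1+w_2$ and $P=w_1w_2$. Then
\begin{equation}\label{r3}
r_3=\frac d8Z_3^2\bigl(1-S^2+2(\kappa+1)P\bigr),\qquad
R=\frac{d^2}8Z_3^2\bigl(2\kappa S-S^2-1+2(\kappa+1)P\bigr).
\end{equation}
The function $\zeta=\log(f_2/f_1)$ satisfies
\begin{equation}\label{zeta}
\Delta\zeta+q\zeta=0,\qquad q=\frac d2\,\frac{\sinh\zeta}{\zeta}\,\frac{\kappa-S}{f_1f_2}.
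\end{equation}
In particular its zeros are simple unless $\zeta\equiv0$. The same holds for every $\log(f_i/f_j)$.

\subsection{Reduction to sign conditions}

\begin{lemma}\label{exit}
If $S$ reaches $1$ from below at a regular time, then $\dot S>0$ there, and $\dot S$ remains positive as long as $S\le2$.
\end{lemma}

\begin{proof}
From \eqref{ricci} and \eqref{ein},
\[
\Delta S=\frac{\dot w_1^2}{w_1}+\frac{\dot w_2^2}{w_2}
+\frac d2Z_3^2\Bigl[(\kappa-3)(2-S)P+(S-1)\bigl(S^2+S-6P\bigr)\Bigr].
\]
Thus $\Delta(1-S)\le C(1-S)$ just before the contact, and Hopf's lemma gives $\dot S>0$. Since $P\le S^2/4$, we have $\Delta S\ge0$ for $1\le S\le2$.
\end{proof}

\begin{lemma}\label{miranda}
Let $F:[-1,1]^N\to\mathbb R^N$ be continuous. Suppose that, for each $i$, $x_iF_i>0$ at those points of the faces $x_i=\pm1$ where $F_1=\dots=F_{i-1}=0$. Then $F$ has a zero.
\end{lemma}

\begin{proof}
For large $C$, the functions $F_i+Cx_i\sum_{j<i}|F_j|$ satisfy the hypotheses of the Poincar\'e--Miranda theorem. They have the same common zeros as the $F_i$.
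\end{proof}

\section{The Ricci-flat limit}

\subsection{Large parameters}

\begin{lemma}\label{growth}
Let $s\ge2$ and $a>0$. There are no functions $A,y$ on a half-line $[t_0,\infty)$ with
\[
A>0,\qquad \dot A>0,\qquad \ddot A\le-aA\dot y^2,\qquad (A^s\dot y)^{\displaystyle\cdot}\ge aA^{s-2}.
\]
\end{lemma}

\begin{proof}
The derivative $\dot A$ is bounded. So $\int_{t_0}^t A^{s-2}$ tends to infinity and is eventually at least a positive multiple of $A^{s-1}$. Hence $\dot y\ge a_1/A$ and $\ddot A\le-a_2/A\le-a_3/t$ for large $t$. This forces $\dot A<0$.
\end{proof}

\begin{lemma}\label{far}
Let $\varepsilon=(\lambda+c^2)^{-1/2}\to0$. Then $T$ is finite, $m(T)^3\asymp\varepsilon$, and $f_1/f_2$ and $f_1/f_3$ tend to zero uniformly on $(0,T]$. If $\lambda$ stays bounded and $c\to+\infty$, then eventually $\dot S<0$ on $[0,T]$ and $L_3(T)>0$.
\end{lemma}

\begin{proof}
Pass to the $\varepsilon$-system and to a subsequence with $(\varepsilon^2\lambda,\varepsilon c)\to(\hat\lambda,\hat c)$. If $\hat\lambda>0$, the limiting solution reaches $H=0$.

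If $\hat\lambda=0$, we may assume $\hat c=1$. At $\varepsilon=0$ we have $r_2+r_3=0$, so $f_2f_3\equiv1$. With $y=\log(f_3/f_2)$, the equations give
\[
H=d\,\dot f_1/f_1,\qquad \ddot f_1=-\tfrac12f_1\dot y^2,\qquad (f_1^d\dot y)^{\displaystyle\cdot}=\tfrac d2f_1^{d-2}\sinh2y .
\]
Thus $\dot y>0$, and $H$ reaches zero by Lemma~\ref{growth}. In the limit $S=e^{-2y}$ and $L_3=\dot y/2$. All the assertions now follow by continuous dependence, because the original $f_1$ is $\varepsilon$ times the rescaled one.
\end{proof}

\subsection{The cones and their unstable manifolds}

Let $u=(\log(f_i/m))_i$ be the shape of the orbit; it lies in a plane. Put
\[
N=\sqrt{H^2/n^2+\lambda},\qquad \xi=\frac H{nN},\qquad d\tau=N\,dt,\qquad e=\tfrac13|u'|^2,
\]
where a prime denotes $d/d\tau$. The constraint reads $R=n(n-1-e)N^2$. Where $R>0$, solutions up to scale are the trajectories of
\begin{equation}\label{flow}
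u_i''=(n-1-e)\Bigl(\frac{nr_i}R-1-\xi u_i'\Bigr),\qquad \xi'=-(1-\xi^2)(1+e).
\end{equation}
Ricci-flat solutions with $H>0$ have $\xi=1$. The function $\sigma(u)=m^2R$ and B\"ohm's monotone quantity $E=m^2N^2$ satisfy, whatever the sign of $R$,
\begin{equation}\label{lyap}
(\log E)'=-2\xi e,\qquad \sigma(u)=n(n-1-e)E .
\end{equation}

By \eqref{ricci}, $G/K$ has four invariant Einstein metrics with $\Ric=(n-1)h$. They are the normal metric $h_0$, and the metrics $h_i$ with $Z_i=(\kappa-1)Z_j=(\kappa-1)Z_l$ for $i=1,2,3$. Their cones are equilibria $p_i$ of \eqref{flow}, with $\xi=1$.

The eigenvalues at $p_i$ are $2$, in the $\xi$-direction, and the roots of $\alpha^2+(n-1)\alpha+\mu=0$ for two values of $\mu$. At $p_0$ both values equal $\mu_0$. At $p_3$ the direction $f_1=f_2$ has $\mu<0$, and the $\zeta$-direction has $\mu=\mu_*$. Here
\begin{equation}\label{mu}
\mu_0=\frac{4(n-1)(\kappa-2)}{2\kappa-1}=4,\ \tfrac{88}7,\ \tfrac{115}4,\qquad
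\mu_*=\frac{4(n-1)(\kappa-2)}{\kappa-1}=10,\ \tfrac{88}3,\ \tfrac{460}7 .
\end{equation}
So all four equilibria are hyperbolic. In $\{\xi\le1\}$, the only trajectory leaving $p_0$ is the sine cone $dt^2+\sin^2t\,h_0$. The unstable manifold $W^u(p_3)$ is two-dimensional and lies in the invariant set $f_1\equiv f_2$.

\begin{lemma}\label{cone}
A solution with $\lambda=0$ and $H>0$ on a half-line converges to one of the $p_i$.
\end{lemma}

\begin{proof}
Let $U_3=\{S\le1/5\}$, and define $U_1,U_2$ by permuting indices. These three sets of shapes are closed and disjoint. Note that $m^2Z_3^2=P^{-2/3}$. If $Z_3$ is the largest $Z_i$ and $S\ge1/5$, then \eqref{r3} gives $\sigma\ge\frac{d^2}{50}P^{-2/3}$. Consequently
\begin{equation}\label{U}
\{\sigma<d^2/50\}\subset U_1\cup U_2\cup U_3,
\end{equation}
and each sublevel set of $\sigma$ lies in $\bigcup U_i$ outside a compact set. On $U_3$,
\begin{equation}\label{push}
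m^2\Delta u_3=\tfrac d{12}P^{-2/3}\bigl(2-\kappa S-S^2+2(\kappa+1)P\bigr)\ge\tfrac d{12}.
\end{equation}

Now $E=\dot m^2$ decreases, and $\ddot m=-\frac13m|\dot u|^2$. If $E\to0$, then $u$ eventually stays in one $U_i$ by \eqref{lyap} and \eqref{U}. This contradicts \eqref{push} and Lemma~\ref{growth}. Thus $m/t$ has a positive limit, and $\int^\infty t|\dot u|^2dt<\infty$. In particular, the oscillation of $u$ on $[s,2s]$ tends to zero.

Multiply $\Delta u_i=r_i-R/n$ by $m^n\phi(t/s)$, where $\phi\ge0$ is a bump function on $[1,2]$, and integrate by parts. It follows that a weighted mean of $m^2(r_i-R/n)$ over $[s,2s]$ tends to zero. Since $\sigma$ is bounded above, \eqref{push} shows that $u$ is bounded. Every limit point of $u$ is then an Einstein shape, so $u$ converges to one of them. Finally, $t\dot u$ is square integrable in $\log t$ and $t^2\Delta u$ is bounded, which gives $t\dot u\to0$.
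\end{proof}

On the set $f_1\equiv f_2$ put $y=\log(f_3/f_1)$, $x=e^{2y}$ and $y_*=\frac12\log(\kappa-1)$. Then $e=\frac29y'^2$, and
\begin{equation}\label{sym}
\Delta y=\frac d4Z_1^2(x-1)(x+1-\kappa),\qquad
\sigma=\frac{d^2}8\sigma_0(x),\quad \sigma_0(x)=x^{1/3}\Bigl(4\kappa-x+\frac{2\kappa-2}x\Bigr).
\end{equation}
The function $\sigma_0$ is positive on $(0,\kappa-1]$. It decreases up to $x=1$ and increases on $[1,\kappa-1]$.

Along a trajectory leaving $p_3$ we have $m^n\dot y\to0$ at the conical point. Near that point $(y-y_*)^2$ is subharmonic. So \eqref{sym} leaves three possibilities:
\begin{itemize}
\item $y\equiv y_*$, which is the sine cone over $h_3$;
\item the trajectory is \emph{outward}: $y>y_*$ and $\dot y>0$ throughout;
\item the trajectory is \emph{inward}: $\dot y<0$ at least until $y$ becomes negative.
\end{itemize}
By Lemma~\ref{cone}, the outward Ricci-flat trajectory reaches $H=0$. On the inward one, \eqref{lyap} keeps $y<y_*$. Hence $R>0$, $H$ never vanishes, and the trajectory converges to $p_0$.

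\subsection{Small singular orbits}

\begin{proposition}\label{limit}
Let $0<\lambda_j\to0$ and $c_j\to c$. Pass to a subsequence, and rescale and translate the solutions $(\lambda_j,c_j)$. Then their Cauchy data at $H=0$ converge to those of one of the following.
\begin{enumerate}
\item[\rm(a)] The solution $(0,c)$. This occurs if it has $T<\infty$.
\item[\rm(b)] A trajectory leaving some $p_i$ and reaching $H=0$. Here $p_i$ is either the limit of the solution $(0,c)$ or $p_0$.
\end{enumerate}
The convergence is smooth on compact subintervals of the limiting solution.
\end{proposition}

\begin{proof}
Case (a) is continuous dependence. Otherwise the solution $(0,c)$ converges to some $p_i$, so the $j$th trajectory comes arbitrarily close to $p_i$. It must leave a fixed neighborhood of $p_i$, since $\xi$ reaches $0$. By hyperbolicity, the exit points accumulate at a point of $W^u(p_i)\setminus\{p_i\}$. If the trajectory through that point reaches $H=0$, we are done. If not, it is an inward Ricci-flat trajectory converging to $p_0$, and we repeat the argument at $p_0$.
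\end{proof}

\section{From the cones to the linear responses}

\subsection{Rotation on a sine cone}

Define the angle $\theta$ of a solution of \eqref{zeta} as a continuous argument of $(\zeta,-f_3\dot\zeta)$. Where $q>0$, it crosses multiples of $\pi/2$ only upwards.

Suppose a sequence of solutions with $\zeta\not\equiv0$ converges to the sine cone over $h_3$ or $h_0$. Normalize $(\zeta,\dot\zeta)$ to have length one at $H=0$. A subsequence of these functions converges to a nonzero solution of
\begin{equation}\label{lin}
\ddot\zeta+n\cot t\,\dot\zeta+\mu\csc^2t\,\zeta=0,
\end{equation}
with $\mu=\mu_*$ or $\mu_0$ respectively. We call it the \emph{normalized limit}.

If $4\mu>(n-1)^2$, every solution of \eqref{lin} has infinitely many zeros near $t=0$. If $\mu=p(n-1-p)$ with $0<p<(n-1)/2$, then $-t\dot\zeta/\zeta$ tends to $p$ or to $n-1-p$ as $t\to0$. We call $\zeta$ \emph{slow} in the first case and \emph{fast} in the second. By \eqref{mu},
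\begin{equation}\label{ps}
\begin{array}{c|ccc}
&d=2&d=4&d=8\\ \hline
\mu_*&\text{oscillatory}&4<p<5&3<p<4\\
\mu_0&p=1&1<p<2&1<p<2
\end{array}
\end{equation}

\begin{lemma}\label{sturm}
Let $1\le k<p<k+1<(n-1)/2$, with $k$ an integer. If a nonzero solution of \eqref{lin} has $\theta\ge0$ near $t=0$, then $\theta(\pi/2)>k\pi/2$. A slow solution does not vanish at $\pi/2$.
\end{lemma}

\begin{proof}
In the variable $s=\cot t$, the equation is $(1+s^2)\zeta_{ss}-(n-2)s\zeta_s+\mu\zeta=0$. For $\mu=k(n-1-k)$ it has a polynomial solution $P_k$ of degree $k$ and parity $(-1)^k$. For $k<(n-1)/2$ these polynomials are orthogonal with respect to $(1+s^2)^{-n/2}ds$, so $P_k$ has $k$ simple real zeros. Its angle therefore starts in $(0,\pi/2)$ and equals $k\pi/2$ at $t=\pi/2$.

Since $-t\dot P_k/P_k\to k<p$, the angle of $\zeta$ exceeds that of $P_k$ for small $t$. Sturm comparison preserves this inequality. For a slow solution whose angle starts in $(0,\pi/2)$, comparison with $P_{k+1}$ also gives $\theta(\pi/2)<(k+1)\pi/2$. So $\theta(\pi/2)$ is not a multiple of $\pi/2$.
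\end{proof}

\subsection{Selection of the slow response}

For an ordered pair $(i,j)$ with third index $l$, put
\[
\varphi=Z_j-Z_i,\quad \delta=L_i-L_j,\quad \Sigma=Z_i+Z_j,\quad s=L_i+L_j,\quad W=H-L_l=ds+(d-1)L_l .
\]
Then $\dot\varphi=-\Sigma\delta-L_l\varphi$. By \eqref{ricci}, the ratio $\rho=\delta/\varphi$ satisfies
\begin{equation}\label{ric}
\dot\rho=-W\rho+\Bigl(\rho^2-\frac d4\Bigr)\Sigma+\frac{5d-4}4Z_l .
\end{equation}
At a simple zero of $\varphi$, the ratio tends to $+\infty$ from the left and to $-\infty$ from the right.

\begin{proposition}\label{slow}
Let $d\in\{4,8\}$. If solutions $(\lambda_j,c_j)$ converge to the sine cone over $h_3$ or $h_0$, then every normalized limit of $\zeta$ is slow.
\end{proposition}

\begin{proof}
Take $(i,j,l)=(1,2,3)$, so that $\rho=-f_3\dot\zeta/(2\sinh\zeta)$. Define
\[
A=W-\frac d2Z_3-\frac{d-1}2\Sigma .
\]
By \eqref{ric},
\begin{equation}\label{bar1}
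\dot\rho=-\frac d2A-\frac{(d-1)(d-4)}4Z_3\qquad\text{when }\rho=\frac d2 .
\end{equation}
For every $\lambda$, equations \eqref{ricci} and \eqref{ein} give
\begin{gather*}
\dot W=-\tfrac d2(s^2+\delta^2)+dsL_3-r_3,\qquad
r_3=\tfrac d8Z_3^2+\tfrac{d-1}4\Sigma^2-\tfrac{3d-2}8\varphi^2,\\
\dot Z_3=Z_3(L_3-s),\qquad \dot\Sigma=-\delta\varphi-L_3\Sigma .
\end{gather*}
When $A=0$ we may substitute $\frac{d-1}2\Sigma=d(s-\frac12Z_3)+(d-1)L_3$. The terms containing $L_3$ cancel, leaving
\begin{equation}\label{bar2}
\dot A=-\frac{d(3d-1)}{2(d-1)}\Bigl(s-\frac{Z_3}2\Bigr)^2-\frac18(2\delta+\varphi)\bigl(2d\,\delta-(3d-2)\varphi\bigr)\qquad\text{when }A=0 .
\end{equation}
This is negative if $\varphi\ne0$ and $\rho\ge d/2$.

We claim that no solution $(\lambda,c)$ meets the open set
\[
\Omega=\{\varphi\ne0,\ \rho>d/2,\ A>0\}.
\]
Since $\rho\to1$ as $t\to0$, a maximal time interval in $\Omega$ would have a left endpoint $t_0>0$. If $\varphi(t_0)=0$, then $\rho\to-\infty$ as $t\downarrow t_0$, which is impossible. Next, $A(t_0)=0$ is excluded by \eqref{bar2}. The remaining case $\rho(t_0)=d/2$, $A(t_0)>0$ is excluded by \eqref{bar1}. This proves the claim.

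On a Ricci-flat cone, $W^2=(n-1)r_3$. For $h_0$ and $h_3$ respectively, the inequality $A>0$ therefore reads
\[
\frac{(3d-1)(9d-8)}8>\frac{(3d-2)^2}4,\qquad \frac{d(3d-1)(3d-2)}{16(d-1)}>\frac{9d^2}{16}.
\]
Both hold. On the cone, the two roots of the right side of \eqref{ric} are the slow and fast limits of $-f_3\dot\zeta/(2\zeta)$. By \eqref{bar1}, $d/2$ lies strictly between them. If the normalized limit were fast, we would have $\rho>d/2$ and $A>0$ at some small fixed time, for all large $j$. This contradicts the claim.
\end{proof}

\section{Closing the metric: global rectangles}

\subsection{Prescribing the nodal number}

\begin{proof}[Proof of Theorem~\ref{main}(A)]
For $c>0$ we have $S=1-4ct+O(t^2)$. Stop the solution at $T$, or at the first return to $S=1$ if that comes earlier. By Lemma~\ref{exit}, the stopping time is continuous on $\{\lambda>0,\ c>0\}$. At that time evaluate
\[
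D=(S-\tfrac14)_+\,\dot S-(1-S)L_3
\]
and the angle $\theta$, chosen in $(0,\pi/2)$ for small $t$. Since $q>0$ up to the stopping time, $\theta$ stays positive.

If the solution returns to $S=1$ by time $T$, then $D>0$. So $D=0$ implies $S<1$ on $(0,T]$. At $T$,
\[
\dot S=-3SL_3+(w_1-w_2)(L_1-L_2),
\]
and the last term vanishes when $\theta\in\frac\pi2\mathbb Z$. In that case $D$ is a negative multiple of $L_3$. Thus
\[
D=0,\qquad\theta=k\pi/2
\]
gives \eqref{odd} for odd $k$ and \eqref{even} for even $k$. In both cases $\zeta$ has exactly $k$ zeros on the reflected solution. We solve these two equations on a rectangle $[c_0,c_1]\times[\lambda_0,\lambda_1]$.

\emph{Three sides.} By Lemma~\ref{far}, choose $\lambda_1$ so that $\zeta>0$ on $(0,T]$ for $\lambda=\lambda_1$ and all $c$. Then $\theta<\pi/2$ on that side. By the same lemma, choose $c_1$ so that $D<0$ for $c=c_1$ and $\lambda\le\lambda_1$. For $c=0$ we have $S=1+w_1>1$. So for small $c_0>0$ the solutions with $c=c_0$ and $\lambda\le\lambda_1$ return to $S=1$ before $T$, and $D>0$.

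\emph{The fourth side.} We claim that, for small $\lambda_0$, the equation $D=0$ implies $\theta>k\pi/2$ on $\lambda=\lambda_0$. Otherwise there are $\lambda_j\to0$ and $c_j\in[c_0,c_1]$ with $D=0$ and $\theta\le k\pi/2$. The limit in Proposition~\ref{limit} has $S\le1$ up to $H=0$, and $D=0$ there.

In case (a), $R\le0$ at $T$, so $S(T)\le1/5$ by \eqref{U}. Also $r_3>0$ throughout, by \eqref{r3}, so $m^nL_3$ increases from zero. Hence $D<0$, a contradiction.

In case (b) the trajectory leaves $p_3$, because the other three cones have $S>1$. On it $S=2e^{-2y}$, and $L_3=\frac23\dot y$ at $H=0$. So $D$ and $\dot y$ have opposite signs. An outward trajectory has $\dot y>0$. An inward one has $\dot y<0$, because $S\le1$ keeps $y>0$. The limit is therefore the sine cone over $h_3$.

The normalized limit of $\zeta$ has $\theta\ge0$ on $(0,\pi/2]$ and $\theta(\pi/2)\le k\pi/2$. For $d=2$ this is impossible, since it has infinitely many zeros. For $d=4,8$ it contradicts Lemma~\ref{sturm} and \eqref{ps}. This proves the claim.

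Lemma~\ref{miranda}, applied to $(-D,\ k\pi/2-\theta)$, gives the required solution.
\end{proof}

\subsection{A second branch in dimensions $13$ and $25$}

The next lemma uses a barrier of the type introduced in \cite[\S3]{Chi}.

\begin{lemma}\label{order}
Let $d\in\{4,8\}$, $\lambda=0$ and $c>0$. As long as $H>0$ and $f_3\ge f_1$, we have $f_3>f_2$.
\end{lemma}

\begin{proof}
Use \eqref{ric} with $(i,j,l)=(2,3,1)$. Initially $\varphi>0$ and $\rho\to-\frac12$. Before $\varphi$ can vanish there is a first time with $\rho=1$, and there $\dot\rho\ge0$.

Up to that time $Z_3$ is the largest $Z_i$, so $r_3>0$ and $L_3>0$. At that time, therefore, $s>\delta=\varphi>0$. Also $W>0$, as one sees from $W=H-L_1$ if $L_1\le0$ and from $W=ds+(d-1)L_1$ otherwise. The constraint gives
\[
W^2=(d-1)\Bigl(\frac Rd+\frac{\delta^2}2\Bigr)+\frac{3d-1}2s^2>\frac{d-1}dR+(2d-1)\varphi^2 .
\]
Scale so that $Z_3=1$. The polynomial
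\[
\frac{d-1}dR+(2d-1)(1-Z_2)^2-\Bigl(\bigl(1-\tfrac d4\bigr)(1+Z_2)+\tfrac{5d-4}4Z_1\Bigr)^2
\]
is concave in $Z_1\in[0,1]$. Its values at the endpoints are
\[
\begin{array}{c|cc}
&Z_1=0&Z_1=1\\ \hline
d=4&\frac{11}2-2Z_2+\frac{11}2Z_2^2&10Z_2+\frac{11}2Z_2^2\\[2pt]
d=8&7+31Z_2+7Z_2^2&112Z_2+7Z_2^2
\end{array}
\]
So it is positive. Then \eqref{ric} gives $\dot\rho<0$, a contradiction.
\end{proof}

\begin{proposition}\label{second}
For $d=4,8$ there is $(\lambda,c)\in\cM_d$ with $c<0$ and nodal number $1$.
\end{proposition}

\begin{proof}
Interchanging the indices $2$ and $3$ changes the sign of $c$. So it suffices to find a solution with $c>0$ for which $\chi=\log(f_3/f_1)$ has its first zero at $T$, and $L_2(T)=0$.

Stop each solution at the earlier of $T$ and the first zero of $\chi$, and evaluate
\[
D_1=H-\chi,\qquad D_2=L_1+L_3-2L_2 .
\]
These are continuous functions of $(\lambda,c)$. We seek a common zero in $[0,c_1]\times[\lambda_0,\lambda_1]$.

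By Lemma~\ref{far}, $D_1<0$ on the sides $c=c_1$ and $\lambda=\lambda_1$ if these values are large. On $c=0$ we have $f_2\equiv f_3$, and \eqref{ricci} gives $\Delta\chi<0$ while $\chi>0$. So $D_2=-\dot\chi>0$ there.

We claim that, for small $\lambda_0$,
\begin{equation}\label{cl}
D_1>0\ \text{ at }(\lambda,c)=(\lambda_0,0),\qquad\quad D_1=0\ \Longrightarrow\ D_2<0\ \text{ on }\lambda=\lambda_0 .
\end{equation}
A sequence of counterexamples with $\lambda_j\to0$ and $c_j\to c$ has $\chi>0$ on $(0,T_j)$. We may assume that either all $c_j=0$, or $D_1=0$ and $D_2\ge0$ for all $j$. By Lemma~\ref{order}, $f_3$ is the largest $f_i$ on the solution $(0,c)$ while $H>0$.

In case (a) of Proposition~\ref{limit}, \eqref{U} gives $S(T)\le1/5$. This is incompatible both with $c=0$ and with $\chi(T)=0$.

In case (b), the limit leaves $p_0$ or $p_3$, and the second can occur only if $c\ne0$. In the first case the normalized limit of $\chi$ is a positive solution of \eqref{lin} on $(0,\pi/2)$, with $\mu=\mu_0$. This contradicts Lemma~\ref{sturm} with $k=1$. In the second case $\chi=y$ has its first zero at $H=0$, so $D_2=\dot y<0$, again a contradiction. This proves \eqref{cl}.

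Divide the boundary of the rectangle into four consecutive arcs: a short arc around the corner $(\lambda_0,0)$, the rest of $c=0$, the two far sides, and the rest of $\lambda=\lambda_0$. After identifying these with the sides of a square, Lemma~\ref{miranda} gives a common zero of $D_1$ and $D_2$. It has $c\neq0$, because $D_2>0$ on $c=0$.
\end{proof}

\section{Why the sequence stops in dimensions $13$ and $25$}

We must first exclude other symmetric solutions with two conical points.

\begin{lemma}\label{inward}
Let $d\in\{4,8\}$. An inward trajectory from $p_3$ with $\lambda>0$ has $y'<0$ as long as $\xi\ge0$.
\end{lemma}

\begin{proof}
Equation \eqref{flow} becomes
\[
y''=-(n-1-e)(\gamma y+\xi y'),\qquad
\gamma=\frac{12(\kappa-1-x)}{4\kappa x-x^2+2\kappa-2}\cdot\frac{x-1}{\log x}.
\]
We first show that, while $\xi\ge0$,
\begin{equation}\label{gap}
(n-1-e)(2-\gamma)>4 .
\end{equation}
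By \eqref{lyap} and \eqref{sym},
\[
x<\kappa-1,\qquad\sigma_0(x)<\sigma_0(\kappa-1),\qquad n-1-e\ge(n-1)\,\sigma_0(1)/\sigma_0(\kappa-1).
\]
We also use $(x-1)/\log x\le(1+x)/2$.

For $d=4$ we have $\sigma_0(1)=21$ and $\sigma_0(3)<21.64<\sigma_0(8/15)$. Hence $n-1-e>10$ and $x>8/15$. The latter gives $11x^2+34x-21>0$, which implies $\gamma<8/5$.

For $d=8$ we have $\sigma_0(1)=24$ and $\sigma_0(7/2)<25.1<\sigma_0(4/9)$. Hence $n-1-e>20$ and $x>4/9$. The latter gives $7x^2+29x-14>0$, which implies $\gamma<9/5$. This proves \eqref{gap}.

Now put
\[
B=(n-2)\xi^2-1,\qquad \Psi=By'+2(n-3)\xi y .
\]
Near $p_3$ we have $\Psi>0$ and $y'<0$. Suppose one of these inequalities first fails at a point with $\xi\ge0$. If $y'=0$ there, then $y<0$, and $\Psi\ge0$ forces $\xi=0$ and $\Psi=0$. If $y'<0$ there, then $\Psi=0$ and $\xi>0$. In both cases
\[
(y,y')=r\bigl(B,\,-2(n-3)\xi\bigr)\qquad\text{for some }r>0 .
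\]
Substituting this into the derivative of $\Psi$ gives
\[
\frac{\Psi'}r=B^2\bigl[(n-1-e)(2-\gamma)-4\bigr]+2(n-2)\,e\,(1-\xi^2)\bigl(1+(n-4)\xi^2\bigr).
\]
This is positive by \eqref{gap}; note that $e>0$ if $B=0$. But $\Psi'>0$ is impossible at a first zero of $\Psi$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(C)]
Let $d\in\{4,8\}$. The set $\cM_d$ is closed in $\{\lambda>0\}$. It is bounded by Lemma~\ref{far}, since $f_1(T)=f_2(T)$. Suppose it contains a sequence with $\lambda_j\to0$. The limit in Proposition~\ref{limit} satisfies \eqref{odd}.

In case (a) we obtain a $G$-invariant Ricci-flat metric on the sphere. This is impossible, because by Bochner's theorem all its Killing fields would be parallel.

In case (b), suppose the limit leaves $p_1$ or $p_2$. Then $f_3$ coincides with $f_2$ or with $f_1$. So \eqref{odd} gives $f_1=f_2=f_3$ and $L=0$ at $H=0$. The limit is then the sine cone over $h_0$, a contradiction.

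If the limit leaves $p_3$, then \eqref{odd} says that $\dot y=0$ at $H=0$. This excludes outward trajectories, and Lemma~\ref{inward} excludes inward ones.

So the limit is the sine cone over $h_3$ or $h_0$. The normalized limit of $\zeta$ vanishes at $\pi/2$, and it is slow by Proposition~\ref{slow}. This contradicts Lemma~\ref{sturm} and \eqref{ps}. Hence $\cM_d$ is compact.

A compact real-analytic set has finitely many components, each connected by piecewise analytic arcs. The volume is constant along an arc of Einstein metrics with fixed Einstein constant. So finitely many volumes occur.

Finally, the nodal number is locally constant on $\cM_d$, since the zeros of $\zeta$ are simple. By (A), $\cM_2$ has infinitely many components.
\end{proof}

\section{Closing the metric with one bubble}

From now on $d=2$, $n=6$ and $\omega=\sqrt{15}/2$. We match the solutions $(\lambda,c)$ with a second family. The \emph{cap} $(\nu,\gamma)$ is the solution with parameters $(\nu,\gamma)$ in which $(f_3,f_1,f_2)$ take the roles of $(f_1,f_2,f_3)$. Thus $f_3$ collapses, and $f_1\equiv f_2$ exactly when $\gamma=0$.

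\subsection{An Einstein metric with one conical point}

Follow the cap $(\nu,0)$, $\nu>0$, on its maximal interval. The function $y=\log(f_3/f_1)$ starts at $-\infty$. By \eqref{sym}, $\dot y>0$ as long as $y\le0$.

Let $J_+$ be the set of $\nu$ for which $y$ reaches $y_*$ with $\dot y>0$ throughout; then $y$ continues to increase. Let $J_-$ be the set of $\nu$ for which $\dot y$ has a first zero with $y<y_*$. At that zero $0<y<y_*$ and $\ddot y<0$. So $J_+$ and $J_-$ are open and disjoint.

If $\nu$ lies in neither set, then $y$ increases and stays below $y_*$. So $R>0$, the trajectory of \eqref{flow} exists for all later $\tau$, and $\xi\to-1$. Moreover $y'\to0$, and $y$ tends to $0$ or $y_*$. After time reversal, the trajectory thus leaves $p_0$ or $p_3$. It is not the sine cone over $h_0$, so it is an inward trajectory from $p_3$.

\begin{proposition}\label{onecone}
All large $\nu$ lie in $J_+$, and all small $\nu$ lie in $J_-$. Hence $\nu_*=\inf J_+$ is positive and lies in neither set. The cap $(\nu_*,0)$ ends in a conical point with link $h_3$.
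\end{proposition}

\begin{proof}
By \eqref{lyap}, $E\ge E(T)=\nu\,m(T)^2$ at all times. By Lemma~\ref{far} this bound is comparable to $\nu^{2/3}$ as $\nu\to\infty$. If $\nu\notin J_+$, then $30E=\sigma\le\sigma(h_3)$ at the turning point of $y$, or in the limit at the conical point. So large $\nu$ lie in $J_+$.

For small $\nu$ we first show that
\begin{equation}\label{Y}
Y:=\dot y+Z_3-Z_1>0\qquad\text{as long as }y<0\text{ and }H\ge0 .
\end{equation}
The equations give $f_1=1+(\frac14-\nu)t^2+\cdots$ and $f_3=t+\frac{\nu-1}6t^3+\cdots$. Therefore $Y=\frac52\nu t+O(t^2)$.

Use \eqref{ric} with $(i,j,l)=(3,1,2)$, so that $\varphi>0$ and $Y=\varphi(\rho-1)$. At a zero of $Y$ we have $H=6L_1+2\varphi$, and the constraint becomes
\[
30L_1^2+20L_1\varphi+2\varphi^2=R-30\nu .
\]
The left side equals $R$ when $L_1=Z_3/2$, and it is increasing in $L_1$ where $H\ge0$. So $L_1<Z_3/2$, and \eqref{ric} gives $\dot\rho=5(Z_3/2-L_1)>0$. This proves \eqref{Y}.

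Suppose that $\nu_j\to0$ and $\nu_j\notin J_-$. The cap $(0,0)$ is the Bryant--Salamon metric, which is asymptotic to the cone over $h_0$ \cite{BS,Chi}. By Proposition~\ref{limit}, the rescaled caps converge on compact subsets of $(0,\pi)$ to the sine cone over $h_0$, on which $f_i=\frac12\sin t$.

The normalized limit of $y$ is a nonzero nondecreasing solution of \eqref{lin} with $\mu=4$. The solutions of that equation are spanned by
\[
\cot t\qquad\text{and}\qquad\cot^4t+6\cot^2t-3 .
\]
So the limit is $-a\cot t$ with $a>0$. The corresponding limit of $Y$ is
\[
\dot y+\frac{4y}{\sin t}=\frac{a(1-4\cos t)}{\sin^2t}.
\]
This is negative at $t=\pi/3$, where $y<0$ and $H>0$, contradicting \eqref{Y}.
\end{proof}

\subsection{Two sign changes near the cone}

Near $p_3$ use analytic coordinates $(a,z,h,X)$, as follows. Put $z=1-\xi$. Let $X\in\mathbb R^2$ be a linear image of $(\zeta,\zeta')$ in which the linearized flow is $-\frac52$ plus positive rotation with speed $\omega$. Let $a$ and $h$ be the unstable and stable eigencoordinates in the direction $f_1=f_2$, oriented by increasing $y$. Correct them by the graphs of the local invariant manifolds, so that
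\[
W^s(p_3)=\{a=z=0\},\qquad W^u(p_3)=\{h=0,\ X=0\}.
\]
Consider the box
\[
\mathcal B=\{|a|\le\eta,\ 0\le z\le\eta_1,\ |(h,X)|\le\eta\},\qquad 0<\eta_1\le\eta\ll1 .
\]
In $\mathcal B$ the norm $|(h,X)|$ decays exponentially and $|(a,z)|$ grows exponentially. Trajectories can leave only through $a=\pm\eta$ or through the \emph{top} $z=\eta_1$, and they do so transversally. Choose $\eta_1$ so small that the reversed cap $(\nu_*,0)$ leaves through the interior of the top.

Since $X=0$ is invariant,
\begin{equation}\label{arg}
(\arg X)'=\omega+O(\text{distance to }p_3),\qquad (\log z)'=2+O(\text{distance to }p_3).
\end{equation}

\emph{The Ricci-flat threshold.} Consider the solutions $(0,c)$ with $c>0$. Let $I_-$ be the set of $c$ for which $S$ returns to $1$ while $H>0$. Let $I_+$ be the set of $c$ for which $T<\infty$ and $S<1$ on $(0,T]$. These sets are open and disjoint. As in Section~5.1, small $c$ lie in $I_-$ and large $c$ lie in $I_+$.

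Put $c_*=\inf I_+$. By \eqref{U}, $S=1$ cannot occur at $H=0$. So the solution $(0,c_*)$ has $S<1$ and $H>0$ for all $t>0$. By Lemma~\ref{cone} it converges to $p_3$. Fix a time $t_0$ from which it stays in the interior of $\mathcal B$. Let $a(c)$ be the $a$-coordinate of the solution $(0,c)$ at $t_0$. This function is analytic near $c_*$.

Let $c$ be close to $c_*$. If $a(c)=0$, then $T=\infty$. If $a(c)<0$, the solution follows the inward Ricci-flat trajectory, so $c\in I_-$. If $a(c)>0$, it follows the outward one, with $S<3/2$ up to $T$ and $S(T)<1$. Lemma~\ref{exit} then shows that $S$ never returns to $1$ before $T$, so $c\in I_+$.

Since $c_*=\inf I_+$, the analytic function $a(c)$ is positive just to the right of $c_*$ and negative just to the left. Fix a short interval $[c_-,c_+]$ around $c_*$ in which $c_*$ is its only zero.

\emph{The caps.} For $(\nu,\gamma)$ near $(\nu_*,0)$, the reversed cap crosses the top at a point $(a^+,h^+,X^+)$. This point depends analytically on $(\nu,\gamma)$, and $|a^+|<\eta$.

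We have $X^+=\gamma\,\Xi(\nu,\gamma)$ with $\Xi$ analytic. Moreover $\Xi(\nu_*,0)\ne0$. Indeed, $\partial_\gamma\zeta$ solves the linear equation \eqref{zeta} along the cap $(\nu_*,0)$, and it has nonzero derivative at the singular orbit.

Now let $\gamma=0$ and let $\nu$ be close to $\nu_*$. If $h^+=0$, the cap ends in the conical point. Otherwise it passes close to the time-reversed equilibrium, and then leaves along a branch on which $y-y_*$ has the sign of $h^+$. If $h^+<0$, then $y$ is not monotone, so $\nu\in J_-$. If $h^+>0$, then $\nu\in J_+$, because after a turning point below $y_*$ the function $y$ would decrease until $y=0$.

As before, analyticity and $\nu_*=\inf J_+$ show that $h^+(\cdot,0)$ changes sign at $\nu_*$. Fix a short interval $[\nu_-,\nu_+]$ in which $\nu_*$ is its only zero. Then fix $\gamma_0>0$ such that $\Xi\ne0$ on $[\nu_-,\nu_+]\times[-\gamma_0,\gamma_0]$, and $\pm h^+(\nu_\pm,\gamma)>0$ for $|\gamma|\le\gamma_0$.

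\subsection{Matching}

Let $c\in[c_-,c_+]$ and let $\lambda>0$ be small. The solution $(\lambda,c)$ is in $\mathcal B$ at time $t_0$. It leaves $\mathcal B$ at a point with coordinates $a^-,h^-,X^-$, which depend continuously on $(\lambda,c)$. We have $X^-\ne0$. Continuing $\arg X$ from $t_0$ defines a continuous angle $\theta^-$.

For $c=c_\pm$ and small $\lambda$, we have $a^-=\pm\eta$. At time $t_0$ we have $z\asymp\lambda$. So for solutions that leave through the top, the time spent in $\mathcal B$ tends to infinity as $\lambda\to0$. For these solutions, uniformly,
\begin{equation}\label{top}
c\to c_*,\qquad (h^-,X^-)\to0,\qquad \theta^-\to\infty .
\end{equation}

Let $j$ be a large integer and put $\gamma=(-1)^js$. On the box
\[
(c,\nu,s,\lambda)\in[c_-,c_+]\times[\nu_-,\nu_+]\times[0,\gamma_0]\times[\lambda_0,\lambda_1]
\]
consider the map
\[
F=\bigl(a^--a^+,\ \ h^+-h^-,\ \ |X^+|-|X^-|,\ \ j\pi+\arg\Xi-\theta^-\bigr).
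\]
We check the hypotheses of Lemma~\ref{miranda}.

The component $F_1$ has the required signs on $c=c_\pm$. If $F_1=0$, the solution $(\lambda,c)$ leaves through the top. Fix $\lambda_1$ small, independently of $j$. By \eqref{top}, when $F_1=0$ the component $F_2$ has the required signs on $\nu=\nu_\pm$, and $F_3>0$ on $s=\gamma_0$. On $s=0$ we have $F_3=-|X^-|<0$.

The angle $\theta^-$ is bounded on $\lambda=\lambda_1$, so $F_4>0$ there for all large $j$. Given $j$, choose $\lambda_0$ by \eqref{top} so that $F_4<0$ on $\lambda=\lambda_0$ whenever $F_1=0$.

Thus $F$ has a zero $(c_j,\nu_j,s_j,\lambda_j)$. At this zero the solution $(\lambda_j,c_j)$ and the reversed cap pass through the same point of the phase space of \eqref{flow}. After both are scaled to $\Ric=6g$, they form one solution, with smooth collapse of $f_1$ at one end and of $f_3$ at the other. This is an Einstein metric on the manifold with singular isotropy groups $K_1,K_3$, which is $S^7$.

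The angle $\theta^-$ is bounded on compact sets of parameters, so $\lambda_j\to0$ as $j\to\infty$. Then \eqref{top} and $F_2=F_3=0$ give
\begin{equation}\label{conv}
c_j\to c_*,\qquad s_j\to0,\qquad \nu_j\to\nu_* .
\end{equation}
The two singular orbits have sizes $b_j=\sqrt{\lambda_j}\to0$ and $\sqrt{\nu_j}\to\sqrt{\nu_*}$. Away from the first, the metrics converge smoothly to the metric of Proposition~\ref{onecone}. After rescaling by $b_j^{-2}$ at the first, they converge to the complete Ricci-flat solution $(0,c_*)$.

\section{Geometry of the sequences}

\begin{proposition}\label{quant}
The metrics of Section~7 satisfy $\omega\log(1/b_j)=j\pi+\theta_*+o(1)$.

For $d=2$, the metrics of Theorem~\ref{main}(A) can be chosen so that, as $k\to\infty$, we have $c_k\to c_*$, the metrics converge on the regular part to the sine cone over $h_3$, and
\[
\omega\log(1/b_k)=k\pi/2+\theta_\pm+o(1).
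\]
The constant $\theta_\pm$ depends only on the parity of $k$.
\end{proposition}

\begin{proof}
Consider solutions with $\lambda\to0$ and $c\to c_*$ whose exit points converge to a point of the top. Let $\tau_0$ correspond to $t_0$, and let $\tau_1$ be the exit time. On $[\tau_0,\tau_1]$ the distance to $p_3$ is at most
\[
C\bigl(e^{-\alpha(\tau-\tau_0)}+e^{-\alpha(\tau_1-\tau)}\bigr)
\]
for some $\alpha>0$. The trajectories converge when time is measured from either endpoint. So the integrals of the error terms in \eqref{arg} converge, by dominated convergence. Since $z(t_0)/b^2$ has a positive limit, we obtain $\tau_1-\tau_0=\log(1/b)+\mathrm{const}+o(1)$, and then
\begin{equation}\label{phase}
\theta^-=\omega\log(1/b)+\mathrm{const}+o(1).
\end{equation}
Together with $F_4=0$ and \eqref{conv}, this proves the first assertion.

For the second, repeat the proof of (A) on $[c_-,c_+]\times[\lambda_0,\lambda_1]$, with $\lambda_1$ small. We have $D>0$ on $c=c_-$ and $D<0$ on $c=c_+$, because $c_\pm\in I_\pm$. The angle $\theta$ is bounded on $\lambda=\lambda_1$. So there is a solution in such a rectangle for every large $k$.

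As $k\to\infty$ we have $\lambda_k\to0$. The limit analysis in Section~5.1 shows that $c_k\to c_*$ and that the limit is the sine cone over $h_3$. From the top of $\mathcal B$ to $H=0$, the flow of the linear equation \eqref{zeta} converges to a fixed invertible linear map. Its action on angles commutes with translation by $\pi$. So $\theta^--k\pi/2$ converges along each parity class, and \eqref{phase} gives the law.
\end{proof}

\begin{proof}[Completion of the proof of Theorem~\ref{main}(B) and (D)]
Label the summands so that $f_1$ and $f_2$ collapse. If the metric has constant curvature, then $\ddot f_i=-\lambda f_i$. It follows that $f_2/f_1$ is monotone, and that $c>0$ because $f_2$ vanishes before $f_3$.

So the metrics with $k\ge3$ in (A), and those of Proposition~\ref{second}, are not round. Neither are those of Section~7, which have $c<0$ in this labeling.

By Ziller's classification \cite{Zil}, the only non-round homogeneous Einstein metric on $S^7$, $S^{13}$ or $S^{25}$ is Jensen's metric on $S^7$. Its isometry algebra $\mathfrak{sp}(2)\oplus\mathfrak{sp}(1)$ does not contain $\mathfrak{su}(3)$. Hence our non-round metrics on spheres are inhomogeneous, and the identity component of the isometry group has the same orbits as $G$.

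An isometry between two of them therefore preserves the distance to the singular orbits and the principal curvatures $L_i$, up to reversing the interval. These data and \eqref{data} determine the $f_i$. So the nodal number and the unordered pair of sizes of the singular orbits are isometry invariants, and an isometry can exchange the singular orbits only if their sizes agree.

For $d=4,8$, the metric with $k=3$ and that of Proposition~\ref{second} have different nodal numbers. This proves (B). In Section~7 the sizes $b_j$ are eventually strictly decreasing, by Proposition~\ref{quant}, and smaller than $\sqrt{\nu_j}$. Discarding finitely many terms proves (D).
\end{proof}

\end{document}
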